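\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S^1}
\newcommand{\F}{\mathcal F}
\newcommand{\Res}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wto}{\rightharpoonup}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[Euler equations in an ergodic porous medium]{Homogenization of the 2D Euler equations\\ in a stationary ergodic perforated domain}
\author{Claude}
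\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an ideal incompressible fluid in a planar domain perforated by a stationary ergodic family of holes, of size comparable to their mutual distance. The volume fraction need not be small and the vorticity may enter the porous medium. We prove that the flow of the cell problem is ergodic for all but countably many directions, and for every direction if the law of the medium is isotropic. In the isotropic case, this answers a question of Duerinckx and Gloria.

For isotropic media, we deduce homogenization for all bounded initial vorticities and all times, with strong convergence of the vorticity. For an arbitrary stationary ergodic medium filling a container, periodic media included, we obtain the same conclusion for a residual set of initial vorticities. Neither result assumes anything on the limit of the solutions.
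\end{abstract}

\maketitle

\section{Introduction}

An ideal fluid slips along the obstacles that it meets, so its motion through a porous medium falls outside the homogenization theory of viscous flows. In dimension two, the first results concern a weakly nonlinear regime \cite{MP,LiMa}. For the full Euler equations, holes which are much smaller than their mutual distance are invisible in the limit \cite{BLM}, whereas holes which almost touch act as a wall \cite{LM}. In between lies the critical regime, where the size $a$ of the holes is comparable to their distance $d$.

This regime was first treated by Hillairet, Lacave and Wu \cite{HLW}. For any configuration with $a/d$ small, they compare the flow with an Euler system in which the Biot--Savart law is modified. Their error contains a term $(a/d)^{3-\eta}$, which does not vanish as the number of holes grows, and their estimate holds only while the vorticity stays away from the porous medium.

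Duerinckx and Gloria \cite{DG} identified the exact limit system, for any volume fraction and with vorticity inside the medium. The difficulty is then to homogenize the transport equation, and both of their results on porous media are conditional. For periodic media, they assume a non-degeneracy condition on the unknown limit point of the solutions, and they leave open how to replace it by an assumption on the data. For random media, they assume a positive answer to their Question~1.1, on the invariant densities of the cell flow. They settle this question when the corrector has bounded second moments, but point out that this generically fails in the plane and that no sufficient statistical assumption is known. In both cases the vorticity converges weakly. The purpose of this paper is to obtain unconditional results, with strong convergence.

\medskip

Let us describe the setting. We fix $\rho\in(0,1)$ and consider closed sets $\xi=\bigcup_n K_n\subset\R^2$ such that:
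\begin{itemize}
\item each hole $K_n$ is the closure of a smooth Jordan domain, has diameter at most $1$, and satisfies the interior and exterior ball conditions with radius $\rho$;
\item $\dist(K_n,K_{n'})\geq\rho$ for $n\neq n'$.
\end{itemize}
Let $\Xi$ be the space of closed subsets of $\R^2$, which is compact and metrizable for the Fell topology, and let $\tau_y\xi=\xi-y$. A \emph{medium} is a Borel probability $\PP$ on $\Xi$, carried by such configurations, which is invariant and ergodic under $(\tau_y)_{y\in\R^2}$. It is \emph{isotropic} if $\PP$ is also invariant under rotations. Discs centered on a Mat\'ern hard-core process or on a random parking process give isotropic media. A periodic array with a uniform random shift is a medium which is not isotropic.

The fluid lives in a domain $D$ and the holes lie in $\Omega\subset D$. We consider two geometries, the first of which is that of \cite{HLW}:
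\begin{itemize}
\item[(P)] $D=\R^2$, and $\Omega$ is the interior of a piecewise smooth Jordan curve, for instance a square;
\item[(C)] $D=\Omega$ is a container, bounded by a smooth Jordan curve.
\end{itemize}
The fluid domain $\F_\eps$ is obtained by removing from $D$ all the holes $\eps K_n$ for which $\eps K_n+B(0,\eps\rho)\subset\Omega$.

\subsection{Main result on the cell problem}

For $e\in\R^2$, let $h_e=h_e(y,\xi)$ be the stream function of the irrotational flow through the infinite medium with mean velocity $e^\perp$. That is, almost surely $h_e\in H^1_\loc(\R^2)$ and
\begin{equation}\label{cell}
\Delta h_e=0\ \text{ in }\R^2\setminus\xi,\qquad \nabla h_e=0\ \text{ in }\xi,\qquad \int_{\partial K_n}\partial_n h_e=0\ \text{ for every hole},
\end{equation}
and $\nabla h_e$ is stationary and square integrable with $\E[\nabla h_e]=e$. This function exists, is unique up to an additive constant, and is linear in $e$; see \cite[Section 8.6]{JKO} and \cite[Section 1.3]{DG}. We identify a random variable $b$ with the stationary field $y\mapsto b(\tau_y\xi)$. We write $h_1,h_2$ for the vectors of the canonical basis, and we set
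\[
\Xi_f=\{\xi:0\notin\xi\},\qquad \bar\theta=\PP(\Xi_f)>0,\qquad \bar A_{ij}=\E[\nabla h_i\cdot\nabla h_j].
\]
The matrix $\bar A$ is symmetric, and $\bar A\geq {\rm I}_2$ by Jensen's inequality.

Given $e\in\Sp$, we say that $\mu\in L^2(\PP)$ is \emph{$e$-invariant} if it vanishes outside $\Xi_f$ and, almost surely,
\begin{equation}\label{invariant}
\div(\mu\nabla^\perp h_e)=0\quad\text{in }\mathcal D'(\R^2).
\end{equation}
The direction $e$ is \emph{resonant} if some $e$-invariant function is not constant on $\Xi_f$. Let $\Res\subset\Sp$ be the set of resonant directions. In a resonant direction, neighboring streamlines may carry the fluid at different mean speeds, which can create oscillations in the vorticity. Question~1.1 of \cite{DG} asks whether $\Res$ is empty for strongly mixing media.

\begin{theorem}\label{main-cell}
For every medium, $\Res$ is at most countable. If the medium is isotropic, $\Res$ is empty.
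\end{theorem}

No mixing is needed. The countable exception cannot be removed in general: for a medium with period lattice $\mathbb Z^2$ and $k\in\mathbb Z^2\setminus\{0\}$, the function $\cos(2\pi h_k)$ shows that $k/|k|$ is resonant.

The proof rests on the following observation. The div-curl lemma makes the invariant functions of two non-parallel directions \emph{independent} under the probability $J\,d\PP$, where $J=\det(\nabla h_1,\nabla h_2)$. A separable space leaves room for only countably many of them. The conclusion is analogous to the theorem of Pugh and Shub \cite{PS} on ergodic elements of ergodic actions. The importance of the positivity of $J$ in this problem was recognized in \cite{DG}, following Alessandrini and Nesi \cite{AN}; we include a short proof of the form that we need.

\subsection{Consequences for the 2D Euler flows}

Let $\omega_0\in L^\infty(D)$ have bounded support. The Euler equations in $\F_\eps$ read
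\begin{equation}\label{Euler-eps}
\left\{
\begin{aligned}
&\partial_t\omega_\eps+u_\eps\cdot\nabla\omega_\eps=0,\quad u_\eps=\nabla^\perp\psi_\eps,\quad \Delta\psi_\eps=\omega_\eps &&\text{in }\F_\eps,\\
&\partial_\tau\psi_\eps=0\ \text{ and }\ \textstyle\int\partial_n\psi_\eps=0&&\text{on the boundary of each hole},\\
&\omega_\eps(0,\cdot)=\omega_0&&\text{in }\F_\eps,
\end{aligned}\right.
\end{equation}
with $u_\eps\to0$ at infinity in case (P), and $\psi_\eps=0$ on $\partial D$ in case (C). There is a unique global solution with bounded vorticity, which is transported by a measure-preserving flow \cite{Yudovich,Kikuchi,MB}. We extend $\omega_\eps$ and $u_\eps$ by zero in the holes.

Set $(\theta,A)=(\bar\theta,\bar A)$ in $\Omega$ and $(\theta,A)=(1,{\rm I}_2)$ in $D\setminus\Omega$. The homogenized system is
\begin{equation}\label{Euler-hom}
\theta\,\partial_t\omega+\div(\omega u)=0,\qquad u=\nabla^\perp\psi,\qquad \div(A\nabla\psi)=\theta\omega,\qquad \omega(0,\cdot)=\omega_0,
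\end{equation}
with the same condition at infinity or on $\partial D$. This is the system of \cite{DG}. When the vorticity vanishes in $\Omega$, it is also the system of \cite{HLW}, with their first-order coefficient replaced by the exact one. In case (C), the substitution
\begin{equation}\label{change}
x=\bar A^{1/2}x',\qquad t=(\det\bar A)^{1/2}\,t',\qquad \psi=\bar\theta\psi'
\end{equation}
turns \eqref{Euler-hom} into the usual Euler system. There is then a unique global weak solution with bounded vorticity; it conserves the $L^2$ norm of $\omega$, and it is smooth if $\omega_0$ is smooth \cite{Yudovich,Kato}.

We say that the solutions of \eqref{Euler-eps} \emph{converge strongly to $(\omega,u)$ on $[0,T]$} if
\begin{equation}\label{conv-vort}
\sup_{0\leq t\leq T}\|\omega_\eps(t)-\omega(t)\|_{L^2(\F_\eps)}\longrightarrow0
\end{equation}
and if, for each $t\in[0,T]$,
\begin{equation}\label{conv-vel}
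\begin{gathered}
u_\eps(t)\wto u(t)\ \text{ in }L^2_\loc(D),\qquad u_\eps(t)\to u(t)\ \text{ in }C^0_\loc(D\setminus\overline\Omega),\\
u_\eps(t)-\sum_{i=1}^2\partial_i\psi(t)\,(\nabla^\perp h_i)(\cdot/\eps)\to0\ \text{ in }L^2_\loc(\Omega).
\end{gathered}
\end{equation}
The statements below hold for all $\xi$ in one set of full probability, which depends only on the medium.

\begin{theorem}\label{main-Euler}
Assume that $\Res=\emptyset$, which holds for every isotropic medium. Let $\omega_0\in L^\infty(D)$ have bounded support.
\begin{enumerate}
\item In case {\rm(C)}, the solutions of \eqref{Euler-eps} converge strongly, on every interval $[0,T]$, to the solution of \eqref{Euler-hom}.
\item In case {\rm(P)}, every sequence $\eps\to0$ has a subsequence along which they converge strongly, on every interval $[0,T]$, to a global weak solution of \eqref{Euler-hom}.
\end{enumerate}
\end{theorem}

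In the second statement the vorticity may start inside the medium, enter it and leave it. A subsequence is extracted because we do not know uniqueness for \eqref{Euler-hom} with discontinuous coefficients.

Our last result allows resonances. In case (C), let $(\bar\omega,\bar u)$ solve \eqref{Euler-hom} with datum $\bar\omega_0\in C_c^\infty(D)$, and define
\begin{equation}\label{def-F}
F(t,x,e)=\big(e\cdot\bar u(t,x),\ \nabla_{t,x}(e\cdot\bar u)(t,x)\big)\in\R^4,\qquad (t,x,e)\in\R\times D\times\Sp.
\end{equation}
We say that $\bar\omega_0$ is \emph{transversal on $[0,T]$} if, at every zero $(t,x,e)$ of $F$ with $t\in[0,T]$ and $x\in\supp\bar\omega(t)$, the differential of $F$ is invertible and $e\notin\Res$. This condition involves only the smooth homogenized solution.

\begin{theorem}\label{main-generic}
Consider any medium, in the geometry {\rm(C)}.
\begin{enumerate}
\item If $\omega_0\in C_c^\infty(D)$ is transversal on $[0,T]$, the solutions of \eqref{Euler-eps} converge strongly on $[0,T]$ to the solution of \eqref{Euler-hom}.
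\item Let $T>0$ and $\omega_0\in C_c^\infty(D)$ with $\int_D\omega_0\neq0$. There exist $\zeta_1,\dots,\zeta_n\in C_c^\infty(D)$ such that $\omega_0+\sum_i s_i\zeta_i$ is transversal on $[0,T]$ for almost every small $s\in\R^n$.
\item Let $M>0$, and endow $Y_M=\{\omega_0:\|\omega_0\|_{L^\infty(D)}\leq M\}$ with the $L^2$ distance. There is a dense $G_\delta$ subset of $Y_M$, independent of $\xi$, for which strong convergence to the solution of \eqref{Euler-hom} holds on every interval $[0,T]$.
\end{enumerate}
\end{theorem}

\begin{remark}
Unlike \cite{HLW}, we need a stationary ergodic structure, and our results give no rate. Unlike \cite{DG}, we consider a bounded porous region, a fixed initial vorticity and no force. Two questions remain open. We do not know whether strong mixing alone implies $\Res=\emptyset$. Nor do we know whether, in a resonant medium, convergence really fails for some exceptional data. For every medium and every datum, Proposition~\ref{prop-limit} shows that the only possible obstruction is a defect carried by the set where $\nabla\psi$ has a resonant direction.
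\end{remark}

Section~\ref{sec-elliptic} is devoted to the elliptic problem and proves Theorem~\ref{main-cell}. Theorems~\ref{main-Euler} and~\ref{main-generic} are proved in Section~\ref{sec-Euler}.

\subsection*{Notations}
We write $\nabla^\perp=(-\partial_2,\partial_1)$, $a\wedge b=a_1b_2-a_2b_1$ and $\one_f=\one_{\Xi_f}$. For a random variable $b$, we set $b^\eps(x)=b(\tau_{x/\eps}\xi)$.

\section{Elliptic analysis}\label{sec-elliptic}

We use two standard facts \cite[Chapters 1 and 7]{JKO}. The first is the ergodic theorem: if $b\in L^1(\PP)$, then almost surely
\begin{equation}\label{ergodic}
b^\eps\wto\E[b]\quad\text{weakly in }L^1_\loc(\R^2).
\end{equation}
In particular, $b^\eps$ is locally equi-integrable along any sequence $\eps\to0$. The second follows from \eqref{ergodic} and the div-curl lemma: if $G,G'\in L^2(\PP)^2$ are almost surely curl-free in $\R^2$, then
\begin{equation}\label{divcurl}
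\E[G\wedge G']=\E[G]\wedge\E[G'].
\end{equation}

Let us fix the set of good configurations. Choose a countable set $\mathcal C$ of bounded random variables which is dense in $L^2(\PP)$. Choose also a countable set $\mathcal T\subset C_c^\infty(\R^2)$ whose elements supported in $B(0,n)$ are $C^1$-dense in $C_c^\infty(B(0,n))$, for each $n$. Let $\mathcal S$ be the set of the random variables
\[
b=\int_{\R^2}\eta(z)\,c\circ\tau_z\,dz,\qquad \eta\in\mathcal T,\ c\in\mathcal C.
\]
They define smooth stationary fields, bounded together with their gradients. For $G\in L^2(\PP)^2$, stationarity gives $\E[G\cdot\nabla b]=-\E\big[c\int\nabla\eta(z)\cdot G\circ\tau_{-z}\,dz\big]$. Hence
\begin{equation}\label{div-test}
\E[G\cdot\nabla b]=0\ \text{ for all }b\in\mathcal S\quad\Longrightarrow\quad \div G=0\ \text{ almost surely}.
\end{equation}
Let $\mathcal B\subset L^2(\PP)$ be the $\mathbb Q$-vector space spanned by $\mathcal C$, $1$, $\one_f$, the $\partial_jh_i$, and the $\nabla^\perp h_i\cdot\nabla b$ with $b\in\mathcal S$. We call $\xi$ \emph{typical} if \eqref{cell} holds and if \eqref{ergodic} holds for $bb'$ and $\one_f|b|$, for all $b,b'\in\mathcal B$. Almost every $\xi$ is typical. For such a $\xi$, we have $\one_{\F_\eps}\wto\theta$ weakly-$*$ in $L^\infty(D)$, because $|\partial\Omega|=0$.

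\subsection{Homogenization of the div-curl problem}

The result of this subsection is of a classical type (compare \cite{JKO,DG}). We prove it because we need it across $\partial\Omega$. A function in $H^1_\loc$ is called \emph{admissible} if it is constant on each hole of $\F_\eps$. Products of admissible functions, and functions of admissible functions, are again constant on the holes. An admissible function $p$ is a \emph{solution with source $f$} in an open set $U$ if
\begin{equation}\label{weak-form}
\int\nabla p\cdot\nabla v=-\int fv\qquad\text{for every admissible $v$ compactly supported in }U.
\end{equation}
Thus $\psi_\eps(t)$ is a solution with source $\omega_\eps(t)$ in $D$.

Let $\Phi_{\eps,i}(x)=\eps h_i(x/\eps)+{\rm const}$, with zero mean on $B(0,1)$. For typical $\xi$, we have $\Phi_\eps\wto{\rm id}$ in $H^1_\loc(\R^2)$ and $\nabla\Phi_{\eps,i}\cdot\nabla\Phi_{\eps,j}\wto\bar A_{ij}$ in $L^1_\loc$. On any $U\Subset\Omega$, and for $\eps$ small, $\Phi_{\eps,i}$ is a solution with source $0$.

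\begin{proposition}\label{prop-elliptic}
Let $\xi$ be typical and let $\eps\to0$ along a sequence.
\begin{enumerate}
\item If $v_\eps$ is admissible and $v_\eps\wto v$ in $H^1_\loc(\Omega)$, then $\int\zeta\,\nabla\Phi_{\eps,i}\cdot\nabla v_\eps\to\int\zeta\,(\bar A\nabla v)_i$ for all $\zeta\in C_c(\Omega)$.
\item Let $p_\eps$ be a solution with source $f_\eps$ in $D$. Assume that $p_\eps\wto p$ in $H^1_\loc(D)$ and $f_\eps\wto f$ weakly-$*$ in $L^\infty(D)$. Then $\div(A\nabla p)=f$ in $D$, $p_\eps\to p$ in $C^1_\loc(D\setminus\overline\Omega)$, and
\[
\nabla p_\eps-\sum_i\partial_ip\,\nabla\Phi_{\eps,i}\to0\quad\text{in }L^2_\loc(\Omega).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $\zeta\in C_c^\infty(D)$, set $T_\eps\zeta=\zeta+\sum_n\chi_n(\zeta(x_n)-\zeta)$. Here the sum runs over the holes of $\F_\eps$, $x_n\in\eps K_n$, and $\chi_n=(1-2\dist(\cdot,\eps K_n)/(\eps\rho))_+$. The function $T_\eps\zeta$ is admissible, its gradient is uniformly bounded, and $|T_\eps\zeta-\zeta|\leq C\eps$. Its support lies within distance $C\eps$ of $\supp\zeta$.

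Let $\zeta\in C_c^\infty(\Omega)$ and $\supp\zeta\subset U\Subset\Omega$. Let $q_\eps$ be solutions in $U$, bounded in $H^1(U)$, with bounded sources. Let $w_\eps$ be admissible and bounded in $H^1(U)$. Testing \eqref{weak-form} with $w_\eps T_\eps\zeta$ gives
\begin{equation}\label{basic}
\limsup_{\eps\to0}\Big|\int\zeta\,\nabla q_\eps\cdot\nabla w_\eps\Big|\leq C\limsup_{\eps\to0}\|w_\eps\|_{L^2(U)},
\end{equation}
with $C$ independent of $(w_\eps)$. Next, for $\varphi\in C^1_c(\R^2)$, the function $\varphi\circ\Phi_\eps$ is admissible and converges to $\varphi$ in $L^2_\loc$. Since $\nabla\varphi(\Phi_\eps)\to\nabla\varphi$ locally in measure and $|\nabla\Phi_\eps|^2$ is locally equi-integrable,
\begin{equation}\label{compo}
\nabla(\varphi\circ\Phi_\eps)-\sum_k\partial_k\varphi\,\nabla\Phi_{\eps,k}\to0\quad\text{in }L^2_\loc.
\end{equation}

To prove (1), we may assume that $\zeta$ is smooth. By \eqref{basic} with $q_\eps=\Phi_{\eps,i}$ and $w_\eps=v_\eps-\varphi\circ\Phi_\eps$, and by \eqref{compo},
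\[
\limsup_{\eps\to0}\Big|\int\zeta\,\nabla\Phi_{\eps,i}\cdot\nabla v_\eps-\int\zeta\,(\bar A\nabla\varphi)_i\Big|\leq C\|v-\varphi\|_{L^2(U)}.
\]
It remains to let $\varphi\to v$ in $H^1(U)$, with $U$ chosen smooth.

We turn to (2). The convergence outside $\overline\Omega$ follows from interior estimates for the Laplacian. Let $\varphi\in C_c^\infty(D)$. The function $\nabla p_\eps\cdot\nabla T_\eps\varphi$ is bounded in $L^2$, and we claim that its weak limit is $A\nabla p\cdot\nabla\varphi$. Outside $\overline\Omega$ this is clear, since $T_\eps\varphi=\varphi$ there. In $\Omega$, \eqref{basic} allows us to replace $T_\eps\varphi$ by $\varphi\circ\Phi_\eps$, and the claim follows from \eqref{compo} and (1). As $|\partial\Omega|=0$, the claim is proved. Testing \eqref{weak-form} with $T_\eps\varphi$ now gives $\div(A\nabla p)=f$.

In particular $p\in C^1(\Omega)$. Given $0\leq\zeta\in C_c^\infty(\Omega)$, choose $\varphi\in C^1_c(\R^2)$ equal to $p$ on a neighborhood $U$ of $\supp\zeta$. Then $w_\eps=p_\eps-\varphi\circ\Phi_\eps\wto0$ in $H^1(U)$, and
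\[
\int\zeta|\nabla w_\eps|^2=\int\zeta\,\nabla p_\eps\cdot\nabla w_\eps-\sum_k\int\zeta\,\partial_k\varphi\,\nabla\Phi_{\eps,k}\cdot\nabla w_\eps+o(1).
\]
The right-hand side tends to zero by \eqref{basic} and (1). We conclude with \eqref{compo}.
\end{proof}

\subsection{Positivity of the Jacobian}

Recall that $J=\nabla h_1\wedge\nabla h_2$. It vanishes outside $\Xi_f$, and $\E[J]=1$ by \eqref{divcurl}.

\begin{lemma}\label{lem-J}
We have $J>0$ almost surely on $\Xi_f$.
\end{lemma}

\begin{proof}
Take $D=\R^2$ and $\Omega=B(0,1)$, and let $e\in\Sp$. By the parallel slit theorem \cite[Chapter VII]{Nehari}, there is an injective holomorphic map $\mathcal P(z)=z+O(1/z)$ from $\F_\eps$ onto the complement of finitely many segments parallel to $e^\perp$. The function $p_\eps^e=e\cdot\mathcal P$ is harmonic and constant on the boundary of each hole. Its conjugate is single-valued, so it has zero flux around each hole. Therefore $p^e_\eps$ is the solution with source $0$ such that $p_\eps^e=e\cdot x+O(1/|x|)$. This solution is unique and depends linearly on $e$. Since $\mathcal P'$ does not vanish, $\nabla p^e_\eps\neq0$ in $\F_\eps$ for every $e\in\Sp$. Hence $\nabla p_\eps^1\wedge\nabla p_\eps^2$ does not vanish in the connected set $\F_\eps$. It tends to $1$ at infinity, so it is positive.

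Let $\ell$ be smooth, equal to $0$ in $B(0,2)$ and to $e\cdot x$ near infinity. Then $\int|\nabla(p_\eps^e-\ell)|^2=\int(p_\eps^e-\ell)\Delta\ell$, where $\Delta\ell$ has compact support and zero mean. By the Poincar\'e inequality, $\nabla p_\eps^e-e$ is bounded in $L^2(\R^2)$. By Proposition~\ref{prop-elliptic}, $p_\eps^e$ converges up to constants to the unique solution of $\div(A\nabla p^e)=0$ with $\nabla p^e-e\in L^2$. This solution is explicit. If $\bar Ae=\lambda e$, then
\[
p^e=\frac{2}{1+\lambda}\,e\cdot x\ \text{ for }|x|<1,\qquad p^e=\Big(1+\frac{1-\lambda}{(1+\lambda)|x|^2}\Big)e\cdot x\ \text{ for }|x|>1.
\]
So $\nabla p^e=2({\rm I}_2+\bar A)^{-1}e$ in $\Omega$ for all $e$, and Proposition~\ref{prop-elliptic} gives
\[
\nabla p_\eps^1\wedge\nabla p_\eps^2-\frac{4}{\det({\rm I}_2+\bar A)}\,J^\eps\to0\quad\text{in }L^1_\loc(\Omega).
\]
Applying \eqref{ergodic} to the negative part of $J$, we find that $J\geq0$.

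Finally, for almost every $\xi$, the field $J$ is real analytic in the connected set $\R^2\setminus\xi$. It is not identically zero, since its spatial mean is $1$. Thus it vanishes only on a negligible subset of $\R^2\setminus\xi$.
\end{proof}

We now have two equivalent probabilities on $\Xi_f$:
\[
P=\bar\theta^{-1}\one_f\,\PP,\qquad Q=J\,\PP.
\]
The first weights the fluid by its volume. As we shall see, the second weights it by its flux.

\subsection{Independence of the invariant functions}

\begin{lemma}\label{lem-algebra}
For $e\in\Sp$, there is a $\sigma$-algebra $\mathcal I_e$ on $\Xi_f$ such that the $e$-invariant functions are exactly the $\mathcal I_e$-measurable elements of $L^2(P)$.
\end{lemma}

\begin{proof}
Let $\mu$ be $e$-invariant, and let $\beta\in C^1(\R)$ be bounded with bounded derivative. The field $V=\nabla^\perp h_e$ is divergence-free, smooth up to the boundary of the fluid domain, and tangent to the holes. In $\R^2\setminus\xi$, equation \eqref{invariant} says that $\mu$ is invariant under the local flow of $V$. The same is then true of $\beta(\mu)$, so that $\div(\beta(\mu)V)=0$ in $\R^2\setminus\xi$.

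Near a hole $K$ we have $|V\cdot\nabla\dist(\cdot,K)|\leq C\dist(\cdot,K)$. Cutting off a test function at distance $\delta$ from $K$ therefore creates an error $O(\delta)$, and the equation holds in all of $\R^2$. Thus $\one_f\beta(\mu)$ is $e$-invariant.

Consequently, the $e$-invariant functions form a closed subspace of $L^2(P)$ which contains the constants and whose bounded elements are stable under products. The sets with $e$-invariant indicator function form a $\sigma$-algebra $\mathcal I_e$. It contains the sets $\{\mu>s\}$, whose indicators are bounded limits of functions $\beta(\mu)$. The converse inclusion follows from the density of simple functions.
\end{proof}

\begin{lemma}\label{lem-indep}
Let $e,e'\in\Sp$ with $e\wedge e'\neq0$. Let $\mu$ and $\mu'$ be bounded, and respectively $e$-invariant and $e'$-invariant. Then
\begin{align}
\E[\mu\nabla h_e]&=\E_Q[\mu]\,e,\label{flux}\\
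\E_Q[\mu\mu']&=\E_Q[\mu]\,\E_Q[\mu'],\label{indep}\\
\E[\mu|\nabla h_e|^2]&=\E_Q[\mu]\;e\cdot\bar Ae.\label{energy}
\end{align}
\end{lemma}

\begin{proof}
Equation \eqref{invariant} means that $\mu\nabla h_e$ is curl-free. For any $k\in\R^2$ we have $\nabla h_e\wedge\nabla h_k=J\,e\wedge k$. So \eqref{divcurl} gives $\E[\mu\nabla h_e]\wedge k=\E[\mu J]\,e\wedge k$, which is \eqref{flux}. Applying \eqref{divcurl} to $\mu\nabla h_e$ and $\mu'\nabla h_{e'}$, we get
\[
\E[\mu\mu'J]\;e\wedge e'=\E[\mu\nabla h_e]\wedge\E[\mu'\nabla h_{e'}]=\E_Q[\mu]\,\E_Q[\mu']\;e\wedge e',
\]
which is \eqref{indep}. Finally, $(\mu\nabla h_e)^\eps$ is the gradient of an admissible function $v_\eps$. Up to constants, $v_\eps\wto\E_Q[\mu]\,e\cdot x$ in $H^1_\loc$ almost surely. Proposition~\ref{prop-elliptic}(1) and \eqref{ergodic} yield \eqref{energy}.
\end{proof}

For Theorem~\ref{main-generic}, we shall need to know that most resonances are weak.

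\begin{proposition}\label{prop-strength}
There is a bounded function $\gamma:\Sp\to[0,\infty)$, vanishing outside $\Res$, such that $\{\gamma>\eta\}$ is finite for every $\eta>0$ and
\begin{equation}\label{strength}
\big|\E_Q[\mu]-\E_P[\mu]\big|\leq\gamma(e)\,{\rm Var}_P(\mu)^{1/2}\quad\text{for every bounded $e$-invariant }\mu.
\end{equation}
\end{proposition}

\begin{proof}
Let $v_e$ be the density of $Q$ with respect to $P$ on $\mathcal I_e$. Set $\gamma(e)=\|v_e-1\|_{L^2(P)}$, which is zero if $e\notin\Res$. Since $\E_Q[\mu]-\E_P[\mu]=\E_P[(v_e-1)(\mu-\E_P[\mu])]$, we have \eqref{strength}.

For $B\in\mathcal I_e$, \eqref{flux}, the Cauchy--Schwarz inequality and \eqref{energy} give
\[
Q(B)^2=\big|\E[\one_B\nabla h_e]\big|^2\leq\PP(B)\,\E[\one_B|\nabla h_e|^2]\leq\|\bar A\|\,P(B)\,Q(B).
\]
Hence $0\leq v_e\leq\|\bar A\|$, and $\gamma$ is bounded.

Let $(e_n)$ be pairwise non-parallel, and set $w_n=v_{e_n}-\E_Q[v_{e_n}]$. These functions are uniformly bounded, and orthogonal in $L^2(Q)$ by \eqref{indep}. They thus tend to zero weakly-$*$ in $L^\infty(Q)$. As $dP/dQ\in L^1(Q)$,
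\[
\gamma(e_n)^2=\E_Q[v_{e_n}]-\E_P[v_{e_n}]=-\E_P[w_n]\longrightarrow0.
\]
This shows that $\{\gamma>\eta\}$ is finite.
\end{proof}

\subsection{End of proof of Theorem~\ref{main-cell}}

Let $e\in\Res$. By Lemma~\ref{lem-algebra}, $\mathcal I_e$ contains a set $B$ with $0<P(B)<1$, and $0<Q(B)<1$ by Lemma~\ref{lem-J}. So there is a bounded $e$-invariant function $\mu_e$ with $\E_Q[\mu_e]=0$ and $\E_Q[\mu_e^2]=1$. By \eqref{indep}, the functions attached to non-parallel directions are orthonormal in $L^2(Q)$. This space is separable, so $\Res$ is at most countable.

Assume that $\PP$ is invariant under a rotation $O$. By uniqueness, $h_{Oe}(Oy,O\xi)=h_e(y,\xi)$ up to a constant. Hence $\xi\mapsto\mu(O^{-1}\xi)$ is $Oe$-invariant whenever $\mu$ is $e$-invariant, and $O\Res=\Res$. For an isotropic medium, $\Res$ is a countable subset of $\Sp$ which is invariant under all rotations. It is therefore empty.\qed

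\section{The homogenized Euler equations}\label{sec-Euler}

Throughout this section, $\xi$ is typical and $\|\omega_0\|_{L^\infty}\leq M$.

\subsection{Description of the limit points}

The next result holds for every medium and in both geometries. Its proof uses stochastic two-scale convergence, in the form due to Zhikov and Piatnitski \cite{ZP}.

\begin{proposition}\label{prop-limit}
Every sequence $\eps\to0$ has a subsequence for which there exist $\omega$, $\psi$, $u=\nabla^\perp\psi$, and bounded functions $m$ and $\sigma\geq0$, with the following properties for every $T>0$.
\begin{enumerate}
\item On $[0,T]$, $\omega$ is weakly continuous in time and has bounded support, and $|\omega|\leq M$. Moreover $\partial_tu\in L^\infty(0,T;L^2(D))$, and \eqref{conv-vel} holds.
\item With the condition of \eqref{Euler-hom} at infinity or on $\partial D$,
\begin{equation}\label{defect}
\theta\,\partial_t\omega+\div\big((\omega+m)u\big)=0,\qquad\div(A\nabla\psi)=\theta\omega,\qquad\omega(0)=\omega_0.
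\end{equation}
\item The defect $m$ vanishes outside $\Omega$ and where $u=0$. Elsewhere $|m|\leq\gamma(\nabla\psi/|\nabla\psi|)\,\sigma$. For almost every $t$,
\begin{equation}\label{variance}
\int_D\theta\,(\omega^2+\sigma^2)(t)\leq\int_D\theta\,\omega_0^2.
\end{equation}
\item For every $\tilde\omega\in C([0,T];L^2(D))$, uniformly in $t\in[0,T]$,
\begin{equation}\label{distance}
\|\omega_\eps(t)-\tilde\omega(t)\|^2_{L^2(\F_\eps)}\longrightarrow\int_D\theta\,\big(\omega_0^2-2\omega(t)\tilde\omega(t)+\tilde\omega(t)^2\big).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
By a diagonal argument, we may fix $T$.

\emph{Step 1: uniform bounds.} The $L^p$ norms of $\omega_\eps$ and the total circulation $\Gamma_\eps=\int\omega_\eps$ are conserved. As $u_\eps$ is tangent to the holes,
\begin{equation}\label{transport}
\partial_t\omega_\eps+\div(\omega_\eps u_\eps)=0\quad\text{in }\mathcal D'((0,T)\times D).
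\end{equation}
In case (C), set $\Psi=0$. In case (P), let $\overline\Omega\subset B(0,R)$, and let $\Psi$ be smooth, zero in $B(0,R)$ and equal to $\frac1{2\pi}\ln|x|$ near infinity. Then $\phi_\eps=\psi_\eps-\Gamma_\eps\Psi$ has its gradient in $L^2(D)$, and
\[
\int\nabla\phi_\eps\cdot\nabla v=-\int(\omega_\eps-\Gamma_\eps\Delta\Psi)\,v
\]
for every admissible $v$ with $\nabla v\in L^2(D)$, vanishing on $\partial D$ in case (C). In case (P) the source has zero mean. So the Poincar\'e inequality bounds $\|\nabla\phi_\eps(0)\|_{L^2}$ in both cases. Subtracting this identity at two times and using \eqref{transport}, we obtain
\[
\|\partial_t\nabla\phi_\eps\|_{L^2}\leq\|\omega_\eps u_\eps\|_{L^2}\leq M\|\nabla\phi_\eps\|_{L^2}+C.
\]
By Gronwall's lemma, $\nabla\phi_\eps$, $\partial_tu_\eps$ and $\omega_\eps u_\eps$ are bounded in $L^\infty(0,T;L^2(D))$. In case (P), interior estimates for $\Delta\psi_\eps=\omega_\eps$ then bound $u_\eps$ uniformly outside $B(0,R+1)$. Hence the support of $\omega_\eps$ stays in a fixed ball.

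\emph{Step 2: compactness.} By \eqref{transport} and the Arzel\`a--Ascoli theorem, along a subsequence $\omega_\eps(t)$ converges weakly in $L^2$, uniformly in $t$. We call the limit $\theta\omega(t)$. Since $|\omega_\eps|\leq M\one_{\F_\eps}$, we have $|\omega|\leq M$. Expanding the square gives \eqref{distance}, because $\{\tilde\omega(t)\}_{t\leq T}$ is compact in $L^2$.

Fix $t$. By Proposition~\ref{prop-elliptic}, every weak limit point $\psi(t)$ of $\psi_\eps(t)$, up to constants in case (P), solves $\div(A\nabla\psi)=\theta\omega$. It satisfies $\nabla(\psi-\Gamma\Psi)\in L^2$ with $\Gamma=\int\theta\omega_0$, and $\psi\in H^1_0(D)$ in case (C). Such a solution is unique, so no further extraction is needed, and \eqref{conv-vel} holds. This proves (1) and (4). On compact subsets of $\Omega$, $\nabla\psi$ is bounded uniformly in $t$. By dominated convergence,
\begin{equation}\label{corrector}
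u_\eps-\sum_i\partial_i\psi\,(\nabla^\perp h_i)^\eps\to0\quad\text{in }L^2_\loc([0,T]\times\Omega).
\end{equation}

\emph{Step 3: the two-scale limit.} Extracting again, we may assume that $\omega_\eps^2\wto q$ weakly-$*$, and that $\omega_\eps b^\eps\wto L_b$ in $L^2((0,T)\times\Omega)$ for every $b\in\mathcal B$. For almost every $(t,x)\in(0,T)\times\Omega$, the map $b\mapsto L_b(t,x)$ is $\mathbb Q$-linear and $|L_b|\leq M\,\E[\one_f|b|]$. So there is a random variable $W=W(t,x)$ with
\[
|W|\leq M\one_f,\qquad L_b=\E[Wb]\quad\text{for all }b\in\mathcal B.
\]
The choice $b=1$ gives $\E_P[W]=\omega$. We set $\sigma^2={\rm Var}_P(W)$ in $\Omega$ and $\sigma=0$ outside. Passing to the limit in $(\omega_\eps-b^\eps)^2\geq0$ gives $q\geq2\E[Wb]-\E[b^2]$. By the density of $\mathcal B$, $q\geq\E[W^2]=\theta(\omega^2+\sigma^2)$ in $\Omega$. Outside $\Omega$ we have $q\geq\omega^2$. Since $\int_Dq(t)=\int_D\theta\omega_0^2$ for almost every $t$, we get \eqref{variance}.

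\emph{Step 4: the flux.} We test \eqref{transport} with $\eps\varphi\,b^\eps$, where $\varphi\in C_c^\infty((0,T)\times\Omega)$ and $b\in\mathcal S$. This gives $\iint\varphi\,\omega_\eps u_\eps\cdot(\nabla b)^\eps\to0$. By \eqref{corrector}, for almost every $(t,x)$,
\[
\sum_i\partial_i\psi(t,x)\;\E\big[W(t,x)\,\nabla^\perp h_i\cdot\nabla b\big]=0\quad\text{for all }b\in\mathcal S.
\]
Where $\nabla\psi\neq0$, \eqref{div-test} shows that $W(t,x)$ is $e$-invariant with $e=\nabla\psi/|\nabla\psi|$. At these points we set $m=\E_Q[W]-\E_P[W]$, and elsewhere we set $m=0$. The bound on $m$ is \eqref{strength}. By \eqref{corrector} and \eqref{flux},
\[
\omega_\eps u_\eps\wto\sum_i\partial_i\psi\;\E[W\nabla^\perp h_i]=(\omega+m)\,u\quad\text{in }(0,T)\times\Omega.
\]
Outside $\overline\Omega$, $u_\eps$ converges strongly and the limit is $\omega u$. As $\omega_\eps u_\eps$ is bounded in $L^2$ and $|\partial\Omega|=0$, we can pass to the limit in \eqref{transport} and obtain \eqref{defect}.
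\end{proof}

\subsection{Non-resonant media: proof of Theorem~\ref{main-Euler}}

If $\Res=\emptyset$, then $\gamma=0$ and $m=0$. So every limit point solves \eqref{Euler-hom}. We claim that
\begin{equation}\label{enstrophy}
\int_D\theta\,\omega(t_0)^2=\int_D\theta\,\omega_0^2\quad\text{for every }t_0>0.
\end{equation}
Once this is known, the weakly continuous function $\omega$ belongs to $C([0,T];L^2)$, and \eqref{distance} with $\tilde\omega=\omega$ gives \eqref{conv-vort}. In case (C), \eqref{enstrophy} and the uniqueness of the limit follow from Yudovich's theory, so the whole family converges.

In case (P), we use Ambrosio's renormalization theorem \cite{Ambrosio} (see also \cite{ADM}): if $B\in BV_\loc(U;\R^n)$ and $w\in L^\infty(U)$ satisfy $\div B=\div(wB)=0$ in an open set $U\subset\R^n$, then $\div(w^2B)=0$ in $U$. We apply it in the variables $(t,x)$ to
\[
B=\big(\theta,\ \one_{(0,t_0)}(t)\,u\big),
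\]
and to the function $w$ equal to $\omega_0$ for $t<0$, to $\omega(t)$ for $0\leq t\leq t_0$, and to $\omega(t_0)$ for $t>t_0$. Both $B$ and $wB$ are divergence-free in $\R^3$.

Let $\mathcal V$ be the finite set of corners of $\partial\Omega$. By the regularity theory for transmission problems \cite[Chapter 4]{McLean}, away from $\mathcal V$ the function $\psi(t)$ is locally $H^2$ up to $\partial\Omega$ from each side, uniformly in $t\leq t_0$. Since also $\partial_tu\in L^\infty(0,t_0;L^2)$, we have $B\in BV_\loc(U)$ with $U=\R\times(\R^2\setminus\mathcal V)$. Hence $\div(w^2B)=0$ in $U$.

Cutting off a test function at distance $r$ from a corner $x_*$ creates an error at most $Cr+C\int_0^{t_0}\|u(t)\|_{L^2(B(x_*,2r))}\,dt$, which tends to zero with $r$. So the equation holds in $\R^3$. As $w$ has bounded support in $x$, integration in $x$ yields \eqref{enstrophy}.\qed

\subsection{Stability estimate}

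From now on, the medium is arbitrary and the geometry is (C). The defect $m$ lives where the velocity has one of countably many directions. Almost everywhere on this set, the direction of the velocity has zero space-time gradient. We exploit this in a relative entropy estimate, which we close by an argument in the spirit of Nagumo's uniqueness criterion \cite{Nagumo}.

\begin{proposition}\label{prop-stab}
Let $\bar\omega_0\in Y_M$ be transversal on $[0,T]$, and let $(\bar\omega,\bar u)$ be the corresponding solution of \eqref{Euler-hom}. There is a constant $C_*$, independent of $\xi$, such that for every $\omega_0\in Y_M$ with $\|\omega_0-\bar\omega_0\|_{L^2}<1$,
\[
\limsup_{\eps\to0}\ \sup_{0\leq t\leq T}\|\omega_\eps(t)-\bar\omega(t)\|_{L^2(\F_\eps)}\leq C_*\|\omega_0-\bar\omega_0\|_{L^2(D)}^{1/2}.
\]
\end{proposition}

\begin{proof}
It is enough to argue along a subsequence given by Proposition~\ref{prop-limit}. Set
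\[
\mathcal E(t)=\bar\theta\int_D\big(\omega_0^2-2\omega(t)\bar\omega(t)+\bar\omega(t)^2\big).
\]
By \eqref{distance}, we must bound $\sup_t\mathcal E(t)$. We have $\mathcal E(0)=\bar\theta\|\omega_0-\bar\omega_0\|_{L^2}^2<1$. By \eqref{variance}, for almost every $t$,
\begin{equation}\label{coercive}
\|\omega-\bar\omega\|_{L^2}^2+\|\sigma\|_{L^2}^2\leq\bar\theta^{-1}\mathcal E.
\end{equation}
We test \eqref{defect} with $\bar\omega$. Since $\int\bar\omega^2$ is constant and $\int\bar\omega\,(u-\bar u)\cdot\nabla\bar\omega=0$, we find
\begin{equation}\label{entropy}
\mathcal E'=-2\int(\omega-\bar\omega)(u-\bar u)\cdot\nabla\bar\omega-2\int m\,u\cdot\nabla\bar\omega.
\end{equation}
Elliptic regularity gives $\|u\|_{L^\infty}\leq C$ and $\|u-\bar u\|_{H^1}\leq C\|\omega-\bar\omega\|_{L^2}$. In particular $|\mathcal E'|\leq C$. Moreover, $\partial_t(\psi-\bar\psi)\in H^1_0(D)$ solves
\[
\div\big(\bar A\nabla\partial_t(\psi-\bar\psi)\big)=-\div\big((\omega+m)u-\bar\omega\bar u\big),
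\]
and $|m|\leq C\sigma$. Setting $\mathcal D=|u-\bar u|+|\nabla_{t,x}(u-\bar u)|$, we deduce from \eqref{coercive} that
\begin{equation}\label{Dbound}
\|\mathcal D(t)\|_{L^2}\leq C\,\mathcal E(t)^{1/2}\quad\text{for almost every }t.
\end{equation}

Where $m\neq0$, the vector $e=\nabla\psi/|\nabla\psi|$ belongs to $\Res$ and satisfies $e\cdot u=0$. For each fixed $e$, the function $e\cdot u$ belongs to $H^1((0,T)\times D)$, so $\nabla_{t,x}(e\cdot u)=0$ almost everywhere on $\{e\cdot u=0\}$. Since $\Res$ is countable, it follows from \eqref{def-F} that
\begin{equation}\label{locked}
\big|F(t,x,\nabla\psi/|\nabla\psi|)\big|\leq\mathcal D(t,x)\quad\text{almost everywhere on }\{m\neq0\}.
\end{equation}

Consider the compact set $\Sigma=\{(t,x,e):t\in[0,T],\ x\in\supp\bar\omega(t),\ e\in\Sp\}$. The zeros of $F$ in $\Sigma$ are non-degenerate, hence finitely many. Let $Z$ be the set of their times, to which we add $0$. Near such a zero $(t_0,x_0,e_0)$, we have $|F|\geq c|t-t_0|$ with $c>0$. Furthermore, $\gamma(e)\to0$ as $e\to e_0$ by Proposition~\ref{prop-strength}, because $e_0\notin\Res$. Away from the zeros, $|F|$ is bounded from below. Therefore, for every $\eta>0$ there is $C_\eta$ such that
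\[
\gamma(e)\leq\kappa(t)\,|F(t,x,e)|\ \text{ on }\Sigma\ \text{ for }t\notin Z,\qquad\text{where }\ \kappa(t)=C_\eta+\frac{\eta}{\dist(t,Z)}.
\]
With \eqref{locked}, this gives $|m|\leq\kappa\,\sigma\,\mathcal D$ almost everywhere on the support of $\bar\omega$. By \eqref{coercive}, \eqref{entropy} and \eqref{Dbound}, there is $C_1$, independent of $\eta$, such that
\[
\mathcal E'\leq C_1\min\big(1,\ (1+\kappa)\,\mathcal E\big).
\]

Let $s\in(0,1)$. We use the first bound where $\dist(t,Z)<s$, a set of measure at most $2|Z|s$. We use the second bound on the rest of $[0,T]$, where the integral of $1/\dist(t,Z)$ is at most $2|Z|\ln((1+T)/s)$. With $\eta=1/(4C_1|Z|)$, Gronwall's lemma yields
\[
\sup_{0\leq t\leq T}\mathcal E(t)\leq C\,s^{-1/2}\big(\mathcal E(0)+s\big).
\]
We take $s=\mathcal E(0)$, or let $s\to0$ if $\mathcal E(0)=0$. This gives $\sup_t\mathcal E(t)\leq C\,\mathcal E(0)^{1/2}$, as required.
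\end{proof}

Taking $\omega_0=\bar\omega_0$ gives \eqref{conv-vort}. Every limit point in Proposition~\ref{prop-limit} then equals $\bar\omega$ on $[0,T]$, so \eqref{conv-vel} holds for the whole family. This proves Theorem~\ref{main-generic}(1).

\subsection{Transversal data}

We prove Theorem~\ref{main-generic}(2). Under \eqref{change}, $e\cdot u$ becomes a positive multiple of $e'\cdot u'$, where $e'=\bar A^{1/2}e/|\bar A^{1/2}e|$. This preserves the zeros of $F$ and their non-degeneracy. We may thus work with the usual Euler equations, $\Res$ being an arbitrary countable set of directions.

Let $(\omega,u,\psi)$ be the smooth solution with datum $\omega_0$, defined for $t\in\R$, and let $X_t$ be its flow. Smooth solutions depend smoothly on finitely many parameters in the datum \cite{EM,Kato}. Their derivatives with respect to the parameters solve
\begin{equation}\label{linearized}
\partial_t\dot\omega+u\cdot\nabla\dot\omega+\dot u\cdot\nabla\omega=0,\qquad\dot u=\nabla^\perp\dot\psi,\qquad\Delta\dot\psi=\dot\omega,\qquad\dot\psi|_{\partial D}=0.
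\end{equation}
This linear problem is well posed for smooth data, forward and backward in time.

Choose a connected collar $N=\{x\in D:\dist(x,\partial D)<\delta\}$ on which $\omega_0=0$. Choose an open ball $B\Subset N$, and set $K_0=\supp\omega_0\cup\overline B$.

\begin{lemma}\label{lem-onto}
For every $(t_0,x_0,e)\in\R\times D\times\Sp$, the linear map
\[
\dot\omega(0)\longmapsto\big(e\cdot\dot u,\ \nabla_x(e\cdot\dot u),\ \partial_t(e\cdot\dot u)\big)(t_0,x_0),
\]
defined on smooth functions supported in $K_0$, is onto $\R^4$.
\end{lemma}

\begin{proof}
Set $B'=X_{t_0}(B)\setminus\{x_0\}$ and $N'=X_{t_0}(N)\setminus\{x_0\}$. The set $N'$ is connected, it contains all points of $D$ close to $\partial D$, and $\omega(t_0)=0$ on $N'$. If $\dot\omega(t_0)=\zeta\in C_c^\infty(B')$, integrating \eqref{linearized} along the flow shows that $\dot\omega(0)$ is supported in $K_0$. It thus suffices to show that if $(\alpha,\beta,\nu)\in\R\times\R^2\times\R$ satisfies
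\begin{equation}\label{annihilate}
(\alpha+\beta\cdot\nabla_x+\nu\,\partial_t)(e\cdot\dot u)(t_0,x_0)=0\quad\text{for all }\zeta\in C_c^\infty(B'),
\end{equation}
then $(\alpha,\beta,\nu)=0$. Let $G$ be the Dirichlet Green function of $D$, and set $H(y)=e\cdot\nabla_x^\perp G(x_0,y)$. This function is harmonic in $D\setminus\{x_0\}$, singular at $x_0$, and zero on $\partial D$. Its flux through $\partial D$ is zero, because the flux of $G(x,\cdot)$ does not depend on $x$. All functions below are taken at time $t_0$.

Suppose that $\nu\neq0$, and take $\zeta=\Delta\varphi$ with $\varphi\in C_c^\infty(B')$. Then $\dot\psi=\varphi$ vanishes near $x_0$, and $\partial_t\dot\omega=-u\cdot\nabla\Delta\varphi$. Since $u$ and $H$ are harmonic in $B'$, \eqref{annihilate} becomes
\[
0=-\int H\,u\cdot\nabla\Delta\varphi=\int\varphi\,\Delta(u\cdot\nabla H)=2\int\varphi\sum_{i,j}\partial_iu_j\,\partial_{ij}H=4\int\varphi\;{\rm Im}(f\bar g).
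\]
Here $f=\partial_{11}\psi-i\partial_{12}\psi$ and $g=\partial_{11}H-i\partial_{12}H$ are holomorphic in $N'$.

The function $f$ is not identically zero. Otherwise $\psi$ would be affine in $N'$ and zero on $\partial D$, hence zero in $N'$. This is impossible, because its flux through $\partial D$ is $\int\omega_0\neq0$. The meromorphic function $g/f$ is real on an open set, so it is a real constant $\lambda$. Thus $H-\lambda\psi$ is affine in $N'$. It vanishes on $\partial D$, so $H=\lambda\psi$ in $N'$. Comparing the fluxes, we get $\lambda=0$. By unique continuation $H=0$ in $D\setminus\{x_0\}$, which is absurd. Therefore $\nu=0$.

Now \eqref{annihilate} says that $y\mapsto(\alpha+\beta\cdot\nabla_x)(e\cdot\nabla^\perp_xG)(x_0,y)$ vanishes in $B'$. Being harmonic, it vanishes in $D\setminus\{x_0\}$. If $\beta\neq0$, it has a singularity of order $|y-x_0|^{-2}$ at $x_0$. So $\beta=0$, and then $\alpha=0$.
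\end{proof}

Let $D_1\Subset D$ be an open set containing $X_t(K_0)$ for all $t\in[0,T]$. By Lemma~\ref{lem-onto} and compactness, there are smooth functions $\zeta_1,\dots,\zeta_n$, supported in $K_0$, with the following property. If $F^s$ denotes the map \eqref{def-F} for the datum $\omega_0+\sum_is_i\zeta_i$, then $\partial_sF^s$ is onto $\R^4$ at $s=0$, at every point of $[-1,T+1]\times\overline{D_1}\times\Sp$. This remains true for small $s$. For small $s$, the support of the vorticity also stays in $D_1$ on $[0,T]$.

We apply the parametric transversality theorem \cite[Chapter 2]{GP}: if a smooth map $(s,z)\mapsto F^s(z)$ is a submersion, then $0$ is a regular value of $F^s$ for almost every $s$. Hence, for almost every small $s$, the zeros of $F^s$ in $(-1,T+1)\times D_1\times\Sp$ are non-degenerate. Likewise, for each $e\in\Res$ and almost every small $s$, $0$ is a regular value of $F^s(\cdot,\cdot,e)$ on $(-1,T+1)\times D_1$. This map goes from dimension $3$ to dimension $4$, so it has no zero. Since $\Res$ is countable, $\omega_0+\sum_is_i\zeta_i$ is transversal on $[0,T]$ for almost every small $s$. This proves Theorem~\ref{main-generic}(2).

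\subsection{Baire argument and conclusion}

The metric space $Y_M$ is complete. The functions $\omega_0\in C_c^\infty(D)$ with $\|\omega_0\|_{L^\infty}<M$ and $\int\omega_0\neq0$ are dense in it. By the previous subsection, for each integer $n\geq1$ the data which are transversal on $[0,n]$ are dense in $Y_M$. Around each of them, take an open ball of radius $r\leq1/n$ with $C_*r^{1/2}\leq1/n$, where $C_*$ is given by Proposition~\ref{prop-stab}. The union $\mathcal O_n$ of these balls is open, dense and independent of $\xi$. By Baire's theorem, $\bigcap_n\mathcal O_n$ is a dense $G_\delta$ set.

Let $\omega_0\in\bigcap_n\mathcal O_n$. There are smooth solutions $\bar\omega^n$ of \eqref{Euler-hom}, bounded by $M$, such that $\|\bar\omega^n(0)-\omega_0\|_{L^2}\leq1/n$ and
\begin{equation}\label{approx}
\limsup_{\eps\to0}\ \sup_{0\leq t\leq n}\|\omega_\eps(t)-\bar\omega^n(t)\|_{L^2(\F_\eps)}\leq\frac1n.
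\end{equation}
Since $\one_{\F_\eps}\wto\bar\theta$, the triangle inequality gives
\[
\bar\theta^{1/2}\sup_{0\leq t\leq T}\|\bar\omega^n(t)-\bar\omega^{n'}(t)\|_{L^2(D)}\leq\frac1n+\frac1{n'}\qquad\text{for }n,n'\geq T.
\]
So $\bar\omega^n$ converges in $C([0,T];L^2(D))$ for every $T$. The limit $\omega$ is a bounded weak solution of \eqref{Euler-hom} with datum $\omega_0$, hence it is the unique one. Letting $n\to\infty$ in \eqref{approx} gives \eqref{conv-vort}, and \eqref{conv-vel} follows from Proposition~\ref{prop-limit}. The proof of Theorem~\ref{main-generic} is complete.\qed

\end{document}
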